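\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Exact asymptotics for isotonic regression\\ in three or more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the first-order behaviour of the least squares estimator over the coordinatewise increasing functions on $[0,1]^d$, $d\geq3$, under Gaussian noise and a random design with density $p$. Uniformly over Lipschitz regression functions $f_0$, the estimator equals a deterministic function, up to an error that is polynomially smaller than its worst-case risk. This function maximises
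\[
\kappa n^{-1/d}\int(\partial_1u\cdots\partial_du)^{1/d}p^{1-1/d}-\frac12\int(u-f_0)^2p
\]
over increasing $u$, where $\kappa$ depends only on $d$. We deduce a deterministic limit at constant signals, the local power of the likelihood ratio test for a monotone trend, and a formula for the bias of linear functionals. For a uniform design we obtain the risk with its leading constant. It is of order $n^{-2/(d+r)}$ for regular signals that depend on $r<d$ covariates, and, when $d\geq7$, of order $n^{-3/(2d)}$ for those that depend on all of them. In particular, the adaptation to irrelevant covariates known for lattice designs fails under random design.
\end{abstract}

\section{Introduction}

When a response is known to increase with each of several covariates, isotonic regression offers an estimate that needs neither a tuning parameter nor an assumption about how the covariates interact \cite{RWD}. It is also a standard test case for empirical risk minimisation over very large classes. With three or more covariates the entropy integral of the class diverges polynomially \cite{GW}, and the Gaussian approximations on which classical asymptotic theory rests are unavailable.

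Let $\mathcal F_d$ be the class of functions on $[0,1]^d$ that are non-decreasing in each coordinate. We observe
\[
Y_i=f_0(X_i)+\epsilon_i,\qquad i=1,\ldots,n,
\]
where $f_0\in\mathcal F_d$, the $\epsilon_i$ are independent $N(0,1)$ variables, and the $X_i$ are independent of them and of each other. Their common law $P$ has a Lipschitz density $p$ on $[0,1]^d$ that is bounded away from zero. We write $\hat f_n$ for the least squares estimator over $\mathcal F_d$ and $\|\cdot\|_n$ for the empirical $L_2$ norm, and study the risk $R(\hat f_n,f_0):=\E\|\hat f_n-f_0\|_n^2$.

For $d=1$, both sharp risk bounds and limit laws are available \cite{Zhang,Durot}. Risk bounds for $d=2$ were obtained by Chatterjee, Guntuboyina and Sen \cite{CGS}. For $d\geq3$, Han, Wang, Chatterjee and Samworth \cite{HWCS} proved that, up to logarithmic factors, the worst-case risk over bounded signals is the minimax rate $n^{-1/d}$, while the risk at a constant signal is $n^{-2/d}$. On a lattice, they also showed that the estimator adapts to signals with irrelevant covariates. Han \cite{Han} traced the minimax optimality to the size of the empirical process indexed by upper sets, a problem going back to Dudley \cite{Dudley}. Finer results have been obtained by changing the estimator: block estimators have better adaptation properties \cite{DZ} and a pointwise limit theory \cite{HZ}.

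A related line of work asks why least squares can be suboptimal over large classes \cite{BM,KGGS}. Kur, Putterman and Rakhlin \cite{KPR} showed that, over a convex class, any suboptimality must be attributed to bias rather than variance. Their argument does not identify the bias. For isotonic regression, its size in more than one dimension was raised as an open question in \cite{Dai}.

The works above bound the error of $\hat f_n$ for $d\geq3$. Our main result, Theorem~\ref{T1}, says what the error is. It shows that $\hat f_n$ is close to the non-random maximiser $T_nf_0$ of
\begin{equation}\label{eq:M}
M_n(u):=\kappa n^{-1/d}A(u)-\frac12\|u-f_0\|_{L_2(P)}^2,\qquad A(u):=\int(\partial_1u\cdots\partial_du)^{1/d}p^{1-1/d}.
\end{equation}
Questions about the estimator thereby become questions in the calculus of variations, and we solve several of them. Two features of the answers stand out.
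\begin{enumerate}
\item Fitting the noise has a deterministic effect. It acts as a penalty of the wrong sign, which rewards $u$ for increasing in all coordinates at once. At a constant signal $c$, the rescaled error $n^{1/d}(\hat f_n-c)$ therefore converges to a fixed function. As a consequence, the likelihood ratio test for a monotone trend is asymptotically a test of one linear contrast.
\item Under a random design, irrelevant covariates are harmful. A regular signal of $r$ variables, $1\leq r<d$, has risk of exact order $n^{-2/(d+r)}$, which is polynomially larger than the lattice bounds of \cite{HWCS}. For $d\geq4$, a signal with one irrelevant covariate is estimated polynomially less accurately than a smooth signal with none.
\end{enumerate}
We treat only random designs, we do not evaluate $\kappa$, and we do not obtain the law of the pointwise fluctuations about $T_nf_0$.

Two ideas in the proofs are borrowed. The use of stationary correctors to define an effective energy comes from stochastic homogenisation; see \cite{DM} for the variational theory. The use of volume-preserving diagonal maps to identify a limit as a geometric mean is familiar from longest chains in random partial orders \cite{BW,DeZ,CEH}. The step that makes these ideas work here is Proposition~\ref{P1}, in which a corrector is built by averaging locally optimal upper sets over all translations.

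Section~\ref{S2} presents the deterministic equivalent and its first consequences, and Section~\ref{S3} the exact risk asymptotics. The proofs follow in Sections~\ref{S4} and~\ref{S5}, with ancillary results in Section~\ref{S6}.

\subsection{Notation}

Throughout, $d\geq3$. We write $\preceq$ for the coordinatewise order, and call a function \emph{increasing} if it is non-decreasing for this order. An \emph{upper set} is a set with an increasing indicator, and a \emph{box} is a product of intervals. We write $|R|$ for volume, $\osc_Ru:=\sup_Ru-\inf_Ru$, $\one:=(1,\ldots,1)$ and $e_j$ for the $j$th unit vector. The $L_2(P)$ norm is $\|\cdot\|$, and $\langle\cdot,\cdot\rangle_n$ is the empirical inner product. We extend $\hat f_n$ from the design points to an increasing function with the same range.

For $a\in[0,\infty)^d$, let $G(a):=(a_1\cdots a_d)^{1/d}$. This function is concave and homogeneous. Hence it is superadditive, and $G(a)\leq\nabla G(\alpha)\cdot a$ for all $\alpha\in(0,\infty)^d$. We set $\tau_n:=\kappa n^{-1/d}$ and $\eta:=n^{-1/3}$. Constants $c,C>0$ may change between occurrences and depend only on $d$, $p$ and the quantities fixed in the statement being proved. In the proofs we assume that $n$ is large.

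\section{A deterministic equivalent}\label{S2}

\subsection{Main result}

The estimator $\hat f_n$ maximises
\[
\M_n(u):=\langle\epsilon,u-f_0\rangle_n-\tfrac12\|u-f_0\|_n^2
\]
over $\mathcal F_d$. Call the maximum $\V_n(f_0)$. Let $V_n(f_0)$ be the supremum of $M_n$ in \eqref{eq:M} over the increasing functions in $C^1([0,1]^d)$. By Lemma~\ref{L2}, this supremum is finite and all maximising sequences have the same limit in $L_2(P)$. This limit is the definition of $T_nf_0$.

For $L\in[0,\infty)^d$, let $\mathcal F_d(L)$ consist of those $f\in\mathcal F_d$ with $|f(x)-f(x')|\leq\sum_jL_j|x_j-x_j'|$. Define $\delta_n=\delta_n(L)$ by
\begin{equation}\label{eq:delta}
n\,\delta_n^d\prod_{j=1}^d\min(1,\delta_n/L_j)=1.
\end{equation}
If $r$ of the $L_j$ are fixed positive numbers and the others vanish, then $\delta_n\asymp n^{-1/(d+r)}$.

\begin{thm}\label{T1}
There exists $\kappa\in(0,\infty)$, depending only on $d$, with the following property. For every $L_*<\infty$ there is a constant $C$ such that, for all $L\in[0,L_*]^d$ and $f_0\in\mathcal F_d(L)$,
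\[
\E\|\hat f_n-T_nf_0\|_n^2+\E|\V_n(f_0)-V_n(f_0)|\leq C\delta_n^{2+1/(48d)}.
\]
\end{thm}

The constant $\kappa$ is defined in \eqref{eq:kappa}. We have not tried to optimise the exponent $1/(48d)$. The next result shows that the error in Theorem~\ref{T1} is negligible compared with the worst-case risk.

\begin{cor}\label{C1}
Uniformly in $L\in[0,L_*]^d$, as $n\to\infty$,
\[
\sup_{f_0\in\mathcal F_d(L)}R(\hat f_n,f_0)\asymp\delta_n^2.
\]
\end{cor}

The usual balance of bias and variance for a histogram estimator is \eqref{eq:delta} with $\delta_n^2$ in place of $\delta_n^d$. This change of exponent is the price of least squares over each class $\mathcal F_d(L)$.

\subsection{Constant signals and testing for a trend}

Let $u_0$ be the maximiser of $A(u)-\|u\|^2/2$, in the sense used above. It is non-zero, since $A$ is homogeneous and not identically zero. Put $u_*:=u_0/\|u_0\|$. The likelihood ratio test of a constant signal against $\mathcal F_d$ rejects when $\Lambda_n:=\sum_i\{\hat f_n(X_i)-\bar Y\}^2$ exceeds its null $(1-\alpha)$-quantile given the design.

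\begin{cor}\label{C2}
If $f_0\equiv c$, then
\[
\E\|n^{1/d}(\hat f_n-c)-\kappa u_0\|_n^2\to0,\qquad n^{2/d}R(\hat f_n,f_0)\to\kappa^2\|u_0\|^2,
\]
and, in mean square,
\[
\Lambda_n^{1/2}-\E(\Lambda_n^{1/2}\mid X_1,\ldots,X_n)-n^{-1/2}\sum_{i=1}^nu_*(X_i)\epsilon_i\to0.
\]
For $h\in L_2(P)$, the power of the test against $c+n^{-1/2}h$ tends to $\Phi\bigl(\int hu_*\,dP-\Phi^{-1}(1-\alpha)\bigr)$, where $\Phi$ is the standard normal distribution function.
\end{cor}

Thus the expected statistical dimension of the monotone cone is asymptotic to $\kappa^2\|u_0\|^2n^{1-2/d}$. Normal approximations for such statistics over general cones, and power formulae in terms of expected projections, are given in \cite{GNP,HSS}. What is new here is the identification of the direction $u_*$.

\subsection{Bias at smooth signals}

\begin{thm}\label{T2}
Let $f_0,\psi\in C^2([0,1]^d)$, and suppose that all first partial derivatives of $f_0$ are positive on $[0,1]^d$. Then, in $L_1$,
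\[
n^{1/d}\langle\hat f_n-f_0,\psi\rangle_n\to\frac{\kappa}{d}\int p^{1-1/d}\,G(\nabla f_0)\sum_{j=1}^d\frac{\partial_j\psi}{\partial_jf_0}.
\]
\end{thm}

Away from the boundary, the bias is therefore, in a weak sense,
\[
-\frac{\kappa n^{-1/d}}{d\,p}\sum_{j=1}^d\partial_j\biggl(\frac{p^{1-1/d}G(\nabla f_0)}{\partial_jf_0}\biggr).
\]
Since $n^{-1/d}\gg n^{-1/2}$, the plug-in estimator of a smooth linear functional is not $\sqrt n$-consistent unless the limit in Theorem~\ref{T2} vanishes.

\section{Exact risk asymptotics}\label{S3}

In this section $P$ is uniform. Independent covariates with continuous marginals reduce to this case by increasing transformations of the coordinates.

\subsection{Signals with irrelevant covariates}

For $1\leq s\leq d$, let $B_s$ be the supremum of $\int_{[0,1]^s}(\partial_1w\cdots\partial_sw)^{1/d}$ over increasing $w\in C^1([0,1]^s)$ with $\int w^2\leq1$. It is finite by Lemma~\ref{L1}.

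\begin{thm}\label{T3}
Let $1\leq r\leq d-1$ and $s:=d-r$. Suppose that $f_0\in C^1([0,1]^d)$ depends only on $x_1,\ldots,x_r$, and that $\partial_1f_0,\ldots,\partial_rf_0$ are positive on $[0,1]^d$. Then
\[
n^{2/(d+r)}R(\hat f_n,f_0)\to\Bigl(\frac{s\kappa B_s}{d}\Bigr)^{2d/(d+r)}\int(\partial_1f_0\cdots\partial_rf_0)^{2/(d+r)}.
\]
\end{thm}

\subsection{Signals that increase in every covariate}

For $0<y\leq1$, define
\[
\Psi(y):=\frac yd+\Bigl(1-\frac1d\Bigr)y^{-1/(d-1)}-1,\qquad J:=\frac1d\int_0^1\{2\Psi(y)\}^{1/2}\,dy.
\]

\begin{thm}\label{T4}
Let $f_0\in C^3([0,1]^d)$ have positive first partial derivatives on $[0,1]^d$. If $d\leq6$, then $R(\hat f_n,f_0)=O(n^{-2/(d+2)}\log^{1/2}n)$. If $d\geq7$, then
\[
n^{3/(2d)}R(\hat f_n,f_0)\to\kappa^{3/2}\,C(f_0),\qquad C(f_0):=J\sum_{j=1}^d\int_{\{x_j=0\}\cup\{x_j=1\}}\frac{G(\nabla f_0)^{3/2}}{\partial_jf_0},
\]
where the integrals are over the faces of the cube.
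\end{thm}

The rate $n^{-2/(d+2)}$ is the minimax rate for Lipschitz signals, and the square of the pointwise rate of the block estimator at such $f_0$ \cite{HZ}. Least squares achieves it, up to a logarithmic factor, for $d\leq6$, and misses it at every such signal for $d\geq7$. The cause is a boundary layer of width $n^{-1/(2d)}$. Table~\ref{Tab} compares our results with the lattice bounds of \cite[Corollary~2]{HWCS}.

\begin{table}[htbp]
\centering
\caption{Risk at a regular signal that depends on $r$ covariates.}\label{Tab}
\medskip
\begin{tabular}{lll}
$r$ & lattice, upper bound & random design, exact order\\ \hline
$0$ & $n^{-2/d}\log^8n$ & $n^{-2/d}$\\
$1,\ldots,d-2$ & $n^{-2/d}\log^8n$ & $n^{-2/(d+r)}$\\
$d-1$ & $n^{-4/(3d)}\log^{16/3}n$ & $n^{-2/(2d-1)}$\\
$d$ & $n^{-1/d}\log^4n$ & $n^{-3/(2d)}$ \ ($d\geq7$)
\end{tabular}
\end{table}

\section{Proofs of results in Section~\ref{S2}}\label{S4}

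The proof of Theorem~\ref{T1} has three steps.
\begin{enumerate}
\item We define $\kappa$ through a stationary problem, and prove a uniform upper bound and a matching construction for the noise term (Propositions~\ref{P1}--\ref{P3}).
\item We use these to compare $\V_n$ with $V_n$.
\item We pass from maxima to maximisers using the projection inequality
\end{enumerate}
\begin{equation}\label{eq:basic}
\tfrac12\|\hat f_n-v\|_n^2\leq\M_n(\hat f_n)-\M_n(v),\qquad v\in\mathcal F_d.
\end{equation}

\subsection{Correctors and the constant $\kappa$}

Let $\Xi=\{(x_i,\epsilon_i)\}$ be a Poisson process of unit intensity on $\R^d$ with independent $N(0,1)$ marks. A \emph{corrector} with slope $a\in[0,\infty)^d$ and amplitude $b$ is a field $W(x)=F(\Xi-x)$, with $F$ measurable, such that for every locally finite configuration $|W|\leq b$ and $x\mapsto a\cdot x+W(x)$ is increasing. By stationarity there is a number $\Gamma$, the \emph{gain} of $W$, such that
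\[
\E\sum_i\epsilon_i\psi(x_i)W(x_i)=\Gamma\int\psi
\]
for all integrable $\psi$. Let $\sigma(a,b)\in[0,b]$ be the supremum of the gains, and put
\begin{equation}\label{eq:kappa}
\kappa:=\sup_{b>0}\sigma(\one,b).
\end{equation}
Correctors can be added and multiplied by positive numbers, so $\sigma$ is non-decreasing, homogeneous and superadditive in $(a,b)$.

We use two changes of variable. First, for $a\in(0,\infty)^d$ the matrix $D=\mathrm{diag}(a)/G(a)$ preserves both the order and the law of $\Xi$. The map $F\mapsto G(a)F(D\,\cdot)$ is therefore a bijection from correctors of slope $\one$ to correctors of slope $a$, and it multiplies amplitude and gain by $G(a)$. Once $\kappa$ is known to be finite, this and monotonicity give
\begin{equation}\label{eq:sym}
\sigma(a,b)\leq\kappa G(a)\qquad\text{for all }a,b.
\end{equation}
Second, given $m\geq1$ and marked points $(x_i,\epsilon_i)$, write
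\[
Z(h):=m^{1-d}\sum_i\epsilon_ih(x_i).
\]
If $\Xi$ has intensity $\ell^d=sm^d$, then $W(x)=\ell^{-1}F(\ell(\Xi-x))$ has slope $a$ and amplitude $b/\ell$, and $\E Z(\psi W)=s^{1-1/d}\Gamma\int\psi$.

Let $k$ be a power of two, and divide $I:=[0,1)^d$ into $k^d$ congruent half-open cells. For an upper set $U\subseteq I$, let $U^-$ be the union of the cells contained in $U$, and $U^+$ the union of those meeting $U$. Both are upper sets, and we call $B=(U^-,U^+)$ the \emph{bracket} of $U$. If a cell meets $U$, its translate by $\one/k$ lies in $U$ whenever it lies in $I$. Hence each of the at most $dk^{d-1}$ diagonal chains of cells contains at most one cell of $U^+\setminus U^-$, and $|U^+\setminus U^-|\leq d/k$.

For an increasing $u$, let $\omega_k(x)$ be its oscillation on the cell containing $x$. With $U_t:=\{u>t\}$, we have
\begin{equation}\label{eq:osc}
\omega_k=\int1_{U_t^+\setminus U_t^-}\,dt,\qquad\int_I\omega_k\leq\frac dk\osc_Iu.
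\end{equation}

\begin{prop}\label{P1}
Let $k\leq m$. Let $(\chi_l)$ be a finite family of non-negative Lipschitz functions with compact support in $(0,1)^d$, such that $\varphi:=\sum_l\chi_l\leq C$. Put
\[
a_l(u):=-\int u\nabla\chi_l+2\one\int\omega_k|\nabla\chi_l|.
\]
In each of the following cases there is a random variable $\Delta$ with $\E\Delta^2\leq C(k/m)^{d-2}$ such that the inequality holds simultaneously for all bounded increasing $u$ on $I$.

(a) If the points form a Poisson process of intensity $m^d$, then
\[
Z(\varphi u)\leq\sum_l\sigma\Bigl(a_l(u),\,m\int\omega_k\chi_l\Bigr)+\Delta\sup_I|u|.
\]

(b) If the points are an independent, identically distributed sample of size $n$, whose intensity on $I$ is at most $\bar qm^d$ with $\bar q\leq C$, then
\[
Z(\varphi u)\leq(1+C\eta)\kappa\bar q^{\,1-1/d}\sum_lG(a_l(u))+\Delta\sup_I|u|.
\]
The constants do not depend on the number of the $\chi_l$ or on their Lipschitz constants.
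\end{prop}

\begin{proof}
For a bracket $B=(U^-,U^+)$ and a weight $\chi$, let
\[
\mu_B(\chi):=\E\max_UZ\bigl(\chi(1_U-1_{U^-})\bigr),
\]
the maximum being over upper sets with $U^-\subseteq U\subseteq U^+$. Write $u=\inf u+\int1_{U_t}\,dt$, where $t$ runs from $\inf u$ to $\sup u$, and let $B(t)$ be the bracket of $U_t$. Lemma~\ref{L4} and the inequality $\mu_B(\varphi)\leq\sum_l\mu_B(\chi_l)$ give
\begin{equation}\label{eq:levels}
Z(\varphi u)\leq\sum_l\int\mu_{B(t)}(\chi_l)\,dt+\Delta\sup_I|u|.
\end{equation}

(a) Fix $B$ and $\chi=\chi_l$. We claim that
\begin{equation}\label{eq:claim}
\mu_B(\chi)\leq\sigma(a_B,mb_B),
\end{equation}
where
\[
a_B:=-\int_{U^-}\nabla\chi+\one\int_{U^+\setminus U^-}|\nabla\chi|,\qquad b_B:=\int_{U^+\setminus U^-}\chi.
\]
Note that $a_B\succeq0$, because $1_{U^-}$ is increasing.

Extend the process to $\R^d$. For $y\in\R^d$, let $U^y$ be a maximiser in the definition of $\mu_B(\chi)$ for the translated configuration $\Xi-y$. It can be chosen measurably, as the union of $U^-$ and the upper orthants of a subset of the points in $U^+$. Put
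\[
h_y:=\chi(1_{U^y}-1_{U^-}),\qquad W(x):=\int_{\R^d}h_y(x-y)\,dy.
\]
Then $W(x)$ is a function of $\Xi-x$, and $0\leq W\leq b_B$. By stationarity,
\[
\E Z(1_IW)=\int\E Z(1_{I-y}h_0)\,dy=\E Z(h_0)=\mu_B(\chi).
\]
For small $t>0$ and $z':=z+te_j$, the monotonicity of $1_{U^y}$ gives
\[
h_y(z')-h_y(z)\geq-\chi(z')\{1_{U^-}(z')-1_{U^-}(z)\}-|\chi(z')-\chi(z)|\,1_{U^+\setminus U^-}(z).
\]
The right-hand side does not depend on $y$. Taking $z=x-y$ and integrating, we find
\[
W(x+te_j)-W(x)\geq-t\,a_{B,j}-o(t),
\]
uniformly in $x$. Thus $a_B\cdot x+W(x)$ is increasing, and \eqref{eq:claim} follows after rescaling to unit intensity.

By \eqref{eq:osc}, $\int a_{B(t)}\,dt\preceq a_l(u)$ and $\int b_{B(t)}\,dt=\int\omega_k\chi_l$. Since $B(t)$ takes finitely many values, (a) follows from \eqref{eq:levels} and the superadditivity of $\sigma$.

(b) Here we use \eqref{eq:sym}; the finiteness of $\kappa$ is deduced from (a) alone in Proposition~\ref{P2}. The maximum in $\mu_B(\chi)$ is non-negative. Its expectation cannot decrease when independent points with centred marks are added, since the old maximiser remains available. Replace $n$ by a Poisson variable with mean $(1+\eta)n$, which is at least $n$ with probability at least $1-2\eta$. Then add points to make the intensity on $I$ equal to $(1+\eta)\bar qm^d$. By \eqref{eq:claim} and \eqref{eq:sym},
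\[
\mu_B(\chi)\leq(1+C\eta)\kappa\bar q^{\,1-1/d}G(a_B).
\]
We conclude as in (a), using the superadditivity of $G$.
\end{proof}

\begin{prop}\label{P2}
We have $0<\kappa<\infty$. For each $w\geq1$ there is a corrector of slope $\one$ and amplitude $Cw$ whose gain $\kappa_w\geq0$ satisfies $\kappa_w\geq\kappa-Cw^{1-d/2}$.
\end{prop}

\begin{proof}
Let $\psi$ be smooth and supported in the open unit ball, with $\psi(0)>0$ and $|\nabla\psi|\leq1$. Sum $\mathrm{sgn}(\epsilon_i)\psi(x-x_i)$ over those points that have no other point within distance $2$. This gives a corrector of slope $\one$ with positive gain, so $\kappa>0$.

Now take any corrector of slope $\one$, with amplitude $b$ and gain $\Gamma$. Let $W$ be its version at intensity $m^d$, where $m=wk$. Apply Proposition~\ref{P1}(a) to $u(x)=\one\cdot x+W(x)$ and a single fixed smooth probability density $\chi_1$, and let $k\to\infty$. We have $\E Z(\chi_1u)=\Gamma$ and $|W|\leq b/m$. By \eqref{eq:osc}, $a_1(u)\preceq(1+o(1))\one$, and eventually $m\int\omega_k\chi_1\leq Cw$, with $C$ independent of $b$. Hence
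\[
\Gamma\leq\sigma(\one,Cw)+Cw^{1-d/2}.
\]
The right-hand side is finite and does not depend on the corrector, which proves both remaining claims.
\end{proof}

The next result transfers these correctors to a sample of fixed size.

\begin{prop}\label{P3}
Suppose that $n$ independent, identically distributed points have intensity $m^dq$ on a box $\Omega$, where $c\leq q\leq C$ and $1\leq w\leq m\leq n$. On an extension of the probability space there are jointly measurable fields $W_{a,s}$, for $a\in(0,\infty)^d$ and $s\in[c/2,C]$, with the following properties. The function $a\cdot x+W_{a,s}(x)$ is increasing, $|W_{a,s}|\leq CwG(a)/m$, and
\[
\E Z(\psi W_{a,s})\geq G(a)\Bigl\{\kappa_ws^{1-1/d}\int\psi-Ce^{-cn^{1/3}}\Bigr\}
\]
whenever $0\leq\psi\leq n$ is supported in $\{x\in\Omega:(1-\eta)q(x)\geq s\}$.
\end{prop}

\begin{proof}
Take a marked Poisson process of unit intensity on $\R^d\times(0,\infty)$, and call the last coordinate the height. Let $\Xi_s$ consist of the points of height at most $sm^d$, projected to $\R^d$. We may realise the sample as the $n$ points above $\Omega$ with the smallest values of $\text{height}/q(x)$. Let $W_{a,s}$ be the corrector of Proposition~\ref{P2}, transformed to slope $a$ and evaluated on $\Xi_s$.

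The sum over $\Xi_s$ that corresponds to $Z(\psi W_{a,s})$ has mean $G(a)\kappa_ws^{1-1/d}\int\psi$. Sample points outside $\Xi_s$ contribute mean zero, because their marks are independent of $W_{a,s}$ and of all positions and heights. A point of $\Xi_s$ in the support of $\psi$ can be missing from the sample only if a Poisson variable with mean $(1-\eta)n$ exceeds $n$. This has probability at most $e^{-cn^{1/3}}$, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

We shall also use a product rule. If $a\cdot x+W(x)$ is increasing, $|W|\leq b$ and $\psi\geq0$ is Lipschitz, then summing over fine subdivisions shows that
\begin{equation}\label{eq:product}
(\psi W)(x+te_j)-(\psi W)(x)\geq-\int_0^t\bigl(a_j\psi+b|\partial_j\psi|\bigr)(x+se_j)\,ds,\qquad t>0.
\end{equation}

\subsection{Proof of Theorem~\ref{T1}}

\emph{Rescaling.} Put $m:=1/\delta_n$. Divide the $j$th coordinate by $\min(1,\delta_n/L_j)$ and all function values by $\delta_n$. The cube becomes a box $\Omega$ with sides at least $1$. The signal becomes an increasing function $g$ that is $1$-Lipschitz in each coordinate. The design has intensity $m^dq$, where $q$ is $p$ in the new coordinates, so $c\leq q\leq C$ and $q$ is $C$-Lipschitz. By \eqref{eq:delta}, $n=m^d|\Omega|\leq Cm^{2d}$.

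In this subsection, $\|h\|^2:=\int_\Omega h^2q$ and $\|h\|_m^2:=m^{-d}\sum_ih(X_i)^2$. We also write $A_S(u):=\int_SG(\nabla u)q^{1-1/d}$. After multiplication by $|\Omega|/\delta_n^2$, the two criteria become
\[
\M(u)=Z(u-g)-\tfrac12\|u-g\|_m^2,\qquad M(u)=\kappa A_\Omega(u)-\tfrac12\|u-g\|^2.
\]
Denote their suprema by $\V,V\geq0$ and their maximisers by $\hat u,Tg$. With $\rho:=m^{-1/(8d)}$, we must show that
\begin{equation}\label{eq:goal}
\E\|\hat u-Tg\|_m^2+\E|\V-V|\leq C\rho^{1/6}|\Omega|.
\end{equation}

Extend $g$ and $q$ to $\R^d$ by composing with the projection onto $\Omega$. Let $\Omega^-$ be obtained by moving each face of $\Omega$ inwards by $2\rho$, and $\Omega^+$ by moving each face outwards by $\rho$. Let $K(x):=\rho^{-d}\chi(x/\rho)$, where $\chi$ is a smooth, even probability density with compact support in $(-\frac12,\frac12)^d$. Write $Q_y:=y+\rho[-\frac12,\frac12)^d$.

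Applying Lemma~\ref{L1} on boxes with sides of order one gives $A_\Omega(u)\leq C|\Omega|+C|\Omega|^{1/2}\|u-g\|$. Therefore
\begin{equation}\label{eq:apriori}
M(u)\geq-|\Omega|\quad\Longrightarrow\quad A_\Omega(u)+\|u-g\|^2\leq C|\Omega|.
\end{equation}
This implies a \emph{stability property}: $V$ changes by $O(\rho|\Omega|)$ if the faces of $\Omega$ are moved by $O(\rho)$, $g$ is changed uniformly by $O(\rho)$, and the two terms of $M$ are multiplied by $1+O(\rho)$. Indeed, \eqref{eq:apriori} holds for both problems. The increasing affine bijection between the two boxes moves points by $O(\rho)$ and has diagonal derivative with entries $1+O(\rho)$. Composition with it transfers near-maximisers in either direction at cost $O(\rho|\Omega|)$.

\medskip
\emph{Upper bound.} Write $\M(u;\varphi)$ for the criterion with its $i$th summand multiplied by $\varphi(X_i)$. Then
\begin{equation}\label{eq:split}
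\M(u)=\int_{\Omega^-}\M\bigl(u;K(\cdot-y)\bigr)\,dy+\int\M\bigl(u;1_{\Omega\setminus(\Omega^-+z)}\bigr)K(z)\,dz.
\end{equation}
The set $\Omega\setminus(\Omega^-+z)$ is a disjoint union of at most $C|\Omega|$ boxes with bounded sides and volume at most $C\rho$. By Lemma~\ref{L3}, the last term in \eqref{eq:split} is at most a variable $S\geq0$ with $\E S\leq C\rho^{1-2/d}|\Omega|\log^Cm$. The same lemma, on boxes with sides of order one, together with \eqref{eq:basic}, gives
\begin{equation}\label{eq:crude}
\E\|\hat u-g\|_m^2\leq2\E\V\leq C|\Omega|\log^Cm.
\end{equation}

Let $k\asymp m^{1/4}$ be a power of two. Put $\bar u:=K*\hat u$ and $H_y:=1+\sup_{Q_y}|\hat u-g|$. For $y\in\Omega^-$, map $Q_y$ onto $I$, which replaces $m$ by $\rho m$, and apply Proposition~\ref{P1}(b) to $\hat u-g(y)$ with the single weight $\chi$. By \eqref{eq:osc}, $a_1\preceq\rho\nabla\bar u(y)+CH_y\one/k$, and $\rho|\nabla\bar u(y)|\leq CH_y$. Since $G(a+s\one)\leq G(a)+Cs^{1/d}(|a|+s)^{1-1/d}$, we obtain
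\begin{equation}\label{eq:lin}
Z\bigl(K(\cdot-y)(\hat u-g)\bigr)\leq(1+C\rho)\kappa q(y)^{1-1/d}G(\nabla\bar u(y))+C\rho^{-1}(k^{-1/d}+\Delta_y)H_y,
\end{equation}
where $\E\Delta_y^2\leq Ck/(\rho m)$. We have absorbed into $\Delta_y$ the term $Z(K(\cdot-y)(g-g(y)))$, whose second moment is at most $C(\rho m)^{2-d}$.

To handle the quadratic term, divide $\Omega$ into congruent cells with sides in $[\rho/k,2\rho/k]$. Let $\mathcal G$ be the event that the number of points in every cell is within a factor $1\pm1/k$ of its mean. By Bernstein's inequality, $\mathbb P(\mathcal G^c)\leq2ne^{-cm}$. By the diagonal argument leading to \eqref{eq:osc}, the cellwise oscillation of $K(\cdot-y)(\hat u-g)^2$ has integral at most $CH_y^2/k$. Hence on $\mathcal G$, using Jensen's inequality,
\begin{equation}\label{eq:quad}
m^{-d}\sum_iK(X_i-y)(\hat u-g)^2(X_i)\geq(1-C\rho)q(y)(\bar u-K*g)^2(y)-CH_y^2/k.
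\end{equation}

On $\mathcal G$, each of the cubes $Q_y\pm\rho\one$ contains at least $c(\rho m)^d$ points. The values of $\hat u$ on these cubes bound its values on $Q_y$ from above and below. So $H_y^2$ is at most $C+C\rho^{-d}m^{-d}\sum(\hat u-g)^2(X_i)$, the sum being over the two cubes, and
\[
\int_{\Omega^-}H_y^2\,dy\leq C|\Omega|+C\|\hat u-g\|_m^2.
\]
Insert \eqref{eq:lin} and \eqref{eq:quad} into \eqref{eq:split}. By stability, the main terms total at most $V+C\rho|\Omega|$. As $k^{-1/d}+(k/\rho m)^{1/2}\leq C\rho^2$, the Cauchy--Schwarz inequality and \eqref{eq:crude} bound the expected error terms on $\mathcal G$ by $C\rho|\Omega|\log^Cm$. On $\mathcal G^c$ we use $\V\leq m^{2-d}\sum_i\epsilon_i^2$. Altogether,
\begin{equation}\label{eq:upper}
\E(\V-V)_+\leq C\rho^{1/6}|\Omega|.
\end{equation}

\emph{Lower bound.} By stability, there is an increasing $u\in C^1(\Omega^+)$ whose criterion on $\Omega^+$ is at least $V-C\rho|\Omega|$. It satisfies the bound in \eqref{eq:apriori} on $\Omega^+$. Lemma~\ref{L1}, applied to thin boxes, gives $A_{\Omega^+\setminus\Omega^-}(u)\leq C\rho^{1/2-1/d}|\Omega|$. Now let $\bar u:=K*u$ on $\Omega$. By Jensen's inequality,
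\begin{equation}\label{eq:D0}
\kappa A_{\Omega^-}(u)-\tfrac12\|\bar u-g\|^2\geq V-C\rho^{1/6}|\Omega|.
\end{equation}
Since $G(\nabla\bar u)\geq K*G(\nabla u)$, it follows that $M(\bar u)\geq V-C\rho^{1/6}|\Omega|$. Lemma~\ref{L2} then gives
\begin{equation}\label{eq:close}
\|\bar u-Tg\|^2\leq C\rho^{1/6}|\Omega|.
\end{equation}
Differentiating the kernel shows that $\|\nabla\bar u\|\leq C|\Omega|^{1/2}/\rho$. As $\nabla u\succeq0$, we also get $\int_{\Omega^-}|\nabla u|\leq C|\Omega|/\rho$.

Let $D$ be the set of $y\in\Omega^-$ with $0<\rho^{2d-2}G(\nabla u(y))\leq\min_j\partial_ju(y)$. Off $D$ we have $G(\nabla u)\leq\rho^2|\nabla u|$, so $A_{\Omega^-\setminus D}(u)\leq C\rho|\Omega|$. For $y\in D$, let $W_y$ be the field of Proposition~\ref{P3} with
\[
w=m^{1/4},\qquad a=\nabla u(y),\qquad s=(1-\eta)\inf_{Q_y}q.
\]
For a large constant $C_1$, put $K_1:=(K-C_1m^{-1/2}\rho^{-d})_+$ and
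\[
v(x):=\bar u(x)+\int_DK_1(x-y)W_y(x)\,dy.
\]
The amplitude $b_y$ of $W_y$ is at most $Cm^{-1/2}\rho\,\partial_ju(y)$ for every $j$. Also $|\partial_jK_1|\leq C\rho^{-d-1}1_{\{K_1>0\}}$ almost everywhere on each line. Hence, for $C_1$ large,
\[
\partial_ju(y)K_1+b_y|\partial_jK_1|\leq\partial_ju(y)K.
\]
Since $\partial_j\bar u=K*\partial_ju$, \eqref{eq:product} shows that $v$ is increasing.

Moreover, $|v-\bar u|$ is bounded by the deterministic function $C(w/m)|\nabla\bar u|$, whose norm is at most $C\rho|\Omega|^{1/2}$. By Propositions~\ref{P2} and~\ref{P3}, and since $\int K_1\geq1-C\rho$,
\[
\E Z(v-g)\geq\kappa A_{\Omega^-}(u)-C\rho|\Omega|.
\]
With \eqref{eq:D0}, this yields
\begin{equation}\label{eq:lower}
\E\V\geq\E\M(v)\geq V-C\rho^{1/6}|\Omega|.
\end{equation}

\emph{Conclusion.} Inequalities \eqref{eq:upper} and \eqref{eq:lower} bound $\E|\V-V|$. By \eqref{eq:basic}, they also give $\E\|\hat u-v\|_m^2\leq C\rho^{1/6}|\Omega|$. The bound on $|v-\bar u|$ and \eqref{eq:close} now prove \eqref{eq:goal}. \qed

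\subsection{Proofs of the consequences}

\begin{proof}[Proof of Corollary~\ref{C1}]
We use the rescaled notation. By Theorem~\ref{T1}, it suffices to show that the largest value of $\|Tg-g\|^2$ is of order $|\Omega|$. The upper bound is \eqref{eq:apriori}.

For the lower bound, divide each side of $\Omega$ into equal intervals with length in $[1,2)$, and fix a small $b>0$. Let $g(x)=\sum_jg_j(x_j)$. If $L_j\geq\delta_n$, let $g_j$ have slope $1$ on the initial segment of length $b$ of each interval, and slope $0$ elsewhere. Otherwise let $g_j=0$. This $g$ comes from a signal in $\mathcal F_d(L)$.

There is an affine function within $db$ of $g$ whose partial derivatives are all at least $b/2$. So $V\geq(cb-Cb^2)|\Omega|$. On the other hand, $\Omega$ splits into at most $C|\Omega|$ boxes of bounded volume, on each of which either $g$ is constant, or the volume and the oscillation of $g$ are both $O(b)$. Lemma~\ref{L1}, applied along a maximising sequence, gives
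\[
V\leq C|\Omega|^{1/2}\|Tg-g\|+Cb^{2-1/d}|\Omega|.
\]
The claim follows by taking $b$ small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C2}]
By homogeneity, $T_nc=c+\tau_nu_0$. The first two claims are thus Theorem~\ref{T1} with $L=0$.

Given the design, $\Lambda_n^{1/2}$ is the Euclidean norm of the projection of $\epsilon$ onto the cone of increasing vectors with mean zero. It is a $1$-Lipschitz function of $\epsilon$. Where it is non-zero, its gradient is the unit vector proportional to $(\hat f_n(X_i)-\bar Y)_i$. By the first claim, the Euclidean distance between this gradient and $n^{-1/2}(u_*(X_i))_i$ tends to zero in probability. Its square is at most $2+2\|u_*\|_n^2$, which is uniformly integrable, so the convergence holds in mean square. The Gaussian Poincar\'e inequality, applied conditionally to $\Lambda_n^{1/2}-n^{-1/2}\sum_iu_*(X_i)\epsilon_i$, gives the expansion.

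The centred conditional quantile of $\Lambda_n^{1/2}$ therefore converges in probability to $\Phi^{-1}(1-\alpha)$. The log-likelihood ratio of the alternative is $n^{-1/2}\sum_ih(X_i)\epsilon_i-\|h\|^2/2+o_P(1)$, and Le Cam's third lemma gives the power.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $f\in C^2([0,1]^d)$ have positive partial derivatives. We first show that $V_n(f)/\tau_n\to A(f)$. Clearly $V_n(f)\geq\tau_nA(f)$.

For the converse, let $\lambda:=p^{1-1/d}\nabla G(\nabla f)$, which is Lipschitz. Let $0\leq\varphi\leq1$ be smooth, with compact support in $(0,1)^d$, and equal to one on $[\rho,1-\rho]^d$. Apply Lemma~\ref{L1} to $2d$ boxes covering the remaining strip, and integrate by parts. For increasing $u\in C^1([0,1]^d)$, this gives
\[
A(u)\leq\int\varphi\lambda\cdot\nabla u+C\|u-f\|+C\rho^{1-1/d}\leq A(f)+C_\rho\|u-f\|+C\rho^{1-1/d}.
\]
Hence $V_n(f)\leq\tau_n\{A(f)+C\rho^{1-1/d}\}+C_\rho^2\tau_n^2$. As $\rho$ is arbitrary, the claim follows. Theorem~\ref{T1}, with $\delta_n^2\asymp n^{-1/d}$, now gives $n^{1/d}\V_n(f)\to\kappa A(f)$ in $L_1$.

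For fixed design and noise, $\V_n(f)=\frac12\|\epsilon\|_n^2-\frac12\min_{u\in\mathcal F_d}\|f+\epsilon-u\|_n^2$ is concave in $f$. Its gradient at $f_0$ is $\hat f_n-f_0-\epsilon$. So, for $t$ of either sign,
\[
t\langle\hat f_n-f_0-\epsilon,\psi\rangle_n\geq\V_n(f_0+t\psi)-\V_n(f_0).
\]
Multiply by $n^{1/d}$ and note that $n^{1/d}\langle\epsilon,\psi\rangle_n\to0$ in $L_1$. Letting $n\to\infty$ and then $t\to0$ from both sides, we find that the limit is $\kappa$ times the derivative of $t\mapsto A(f_0+t\psi)$ at zero. This is the stated expression.
\end{proof}

\section{Proofs of results in Section~\ref{S3}}\label{S5}

Write $f=f_0$ and $\tau=\tau_n$. Let $V(\theta)$ and $\V(\theta)$ be the suprema of $M_n$ and $\M_n$ when the quadratic term is multiplied by $\theta>0$. Evaluating these criteria at the maximisers for $\theta=1$ gives
\begin{equation}\label{eq:theta}
V(\theta)-V(1)\geq\frac{1-\theta}2\|T_nf-f\|^2,\qquad\E\V(\theta)-\E\V(1)\geq\frac{1-\theta}2R(\hat f_n,f).
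\end{equation}
Letting $\theta\to1$ from both sides, we can therefore read off the risk from an expansion of $V(\theta)$ or $\E\V(\theta)$ whose leading non-constant term is differentiable in $\theta$.

\subsection{Proof of Theorem~\ref{T3}}

Write points as $(x,z)\in[0,1]^r\times[0,1]^s$. Let $t:=\tau^{d/(d+r)}$ and $\gamma:=(\partial_1f\cdots\partial_rf)^{1/d}$. We shall show that
\begin{equation}\label{eq:v}
\frac{V(\theta)}{t^2}\to v(\theta):=\int_{[0,1]^r}\sup_{y\geq0}\Bigl\{\gamma(x)B_sy^{s/d}-\frac{\theta y^2}2\Bigr\}\,dx.
\end{equation}
A direct calculation gives $-2v'(1)=\int(s\gamma B_s/d)^{2d/(d+r)}$. By \eqref{eq:theta}, this is the limit of $\|T_nf-f\|^2/t^2$. Since $\delta_n\asymp t$, Theorem~\ref{T1} then completes the proof.

For the lower bound in \eqref{eq:v}, take $u=f+t\,y(x)w(z)$, where $y\geq0$ and $w$ are $C^1$, $w$ is increasing and $\int w^2=1$. For small $t$ this function is increasing. Its criterion, divided by $t^2$, tends to
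\[
\int\gamma y^{s/d}\int(\partial_1w\cdots\partial_sw)^{1/d}-\frac\theta2\int y^2.
\]
The supremum over $w$ and $y$ is $v(\theta)$.

For the upper bound, divide $[0,1]^r$ into cubes with side of order $t$. If $E$ is a union of such cubes, Lemma~\ref{L1} gives
\[
\tau\int_{E\times[0,1]^s}G(\nabla u)\leq Ct\bigl(|E|^{1/2}\|u-f\|+|E|t\bigr).
\]
We may therefore restrict attention to $u$ with $\|u-f\|\leq Ct$. For such $u$ and fixed $\rho>0$, the region where $x\notin[2\rho,1-2\rho]^r$ contributes at most $C\rho^{1/2}t^2$.

On $S:=[\rho,1-\rho]^r\times[0,1]^s$, let $\bar u$ and $\bar f$ be the convolutions of $u$ and $f$, in $x$ only, with a smooth kernel of width $\rho$. Put
\[
w:=\frac{\bar u-\bar f}t,\qquad H:=\Bigl(\prod_{j>r}\partial_jw\Bigr)^{1/d}.
\]
The function $w$ is increasing in $z$, and $\int_Sw^2\leq C$. By Jensen's inequality, the criterion of $u$ divided by $t^2$ is at most
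\begin{equation}\label{eq:smoothed}
\int_S\Bigl\{\Bigl(\prod_{j\leq r}\partial_j\bar u\Bigr)^{1/d}H-\frac{\theta w^2}2\Bigr\}+C\rho^{1/2}.
\end{equation}
Let $e:=\max_{j\leq r}|\partial_j\bar u-\partial_j\bar f|$, so that $\int_Se^2\leq Ct^2/\rho^2$. With $\bar\gamma:=(\prod_{j\leq r}\partial_j\bar f)^{1/d}$,
\[
\Bigl(\prod_{j\leq r}\partial_j\bar u\Bigr)^{1/d}\leq\bar\gamma+C(e^{1/d}+e^{r/d}).
\]
The last term tends to zero in $L_{2d/r}(S)$, uniformly in $u$. The conjugate exponent is $2d/(d+s)$, and $H$ is bounded in $L_{2d/(d+s)}(S)$ by Lemma~\ref{L1}, applied for each $x$ with $\beta=2/(d+s)$. So we may replace the first factor in \eqref{eq:smoothed} by $\bar\gamma$, at cost $o(1)$.

By the definition of $B_s$, the resulting integral is at most $v(\theta)$ computed with $\bar\gamma$ on $[\rho,1-\rho]^r$. Letting $n\to\infty$ and then $\rho\to0$ proves \eqref{eq:v}. \qed

\subsection{Proof of Theorem~\ref{T4}}

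The error in Theorem~\ref{T1} is too large for this result, so we return to Propositions~\ref{P1} and~\ref{P3}. Put
\[
m:=n^{1/d},\qquad t:=\tau^{1/2},\qquad w:=m^{2/(d+2)},\qquad h:=(w/m)^{1/3}.
\]
Then $\langle\epsilon,\cdot\rangle_n=Z(\cdot)/m$ and $(w/m)^2=w^{1-d/2}/m=n^{-2/(d+2)}$. Also $\eta\leq h^2$ and $w/m=o(t)$. Let
\[
r_n:=n^{-2/(d+2)}\log^{1/2}n+\tau h^2+th^4.
\]
If $d\leq6$, then $r_n+t^3=O(n^{-2/(d+2)}\log^{1/2}n)$. If $d\geq7$, then $h^2=o(t)$ and $r_n=o(t^3)$. By \eqref{eq:theta}, it therefore suffices to prove that, for each fixed $\theta>0$,
\begin{equation}\label{eq:expansion}
\E\V(\theta)=\tau A(f)+
\begin{cases}
O(r_n+t^3)&\text{if }d\leq6,\\
\theta^{-1/2}C(f)t^3+o(t^3)&\text{if }d\geq7.
\end{cases}
\end{equation}

Fix a small $\rho>0$. From now on constants may depend on $\rho$, except that $o_\rho(1)$ denotes a quantity that does not depend on $n$ and tends to zero with $\rho$. For a face $F$ normal to $e_j$, define
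\[
S_j:=\frac{\{G(\nabla f)/\theta\}^{1/2}}{\partial_jf},\qquad\xi_F(x):=\frac{\dist(x,F)}{tS_j(x)}.
\]
For bounded, compactly supported $\phi$, a change of variables gives
\begin{equation}\label{eq:layer}
\sum_F\int G(\nabla f)\phi(\xi_F)=t\,\frac{C(f)}{\theta^{1/2}J}\int_0^\infty\phi+o(t).
\end{equation}
By the \emph{layer} we mean the set within distance $Ct$ of the boundary. It has volume $O(t)$. The part within distance $Ct$ of two faces has volume $O(t^2)$, and contributes only $O(t^4)$ to the layer integrals below.

Finally, let $c_\alpha$, $\alpha\in h\mathbb Z^d$, be the multilinear tent functions on the grid $h\mathbb Z^d$. They satisfy $\sum_\alpha c_\alpha=1$, $\sum_\alpha\alpha c_\alpha(a)=a$ and $\sum_\alpha|\nabla c_\alpha|\leq C/h$. On compact sets they interpolate a smooth function with error $O(h^2)$, and the error has Lipschitz constant $O(h)$.

\medskip
\emph{Lower bound.} If $d\leq6$, let $u:=f$ and $\beta:=C_1h^2$, where $C_1$ is a large constant. If $d\geq7$, take $z_\rho$ from Lemma~\ref{L5} and let
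\[
u:=f+t\sum_F\pm\{G(\nabla f)/\theta\}^{1/2}z_\rho(\xi_F),\qquad\beta:=C_1h^2\bigl(1+t^{-1}e^{-\dist(\cdot,\partial[0,1]^d)/t}\bigr),
\]
with the plus sign for the faces $\{x_j=0\}$. In this case, near a single face $F$ normal to $e_j$,
\[
\nabla u=\nabla f+z_\rho'(\xi_F)\,\partial_jf\,e_j+O(t).
\]
So \eqref{eq:layer} and Lemma~\ref{L5} give
\begin{equation}\label{eq:ansatz}
\tau A(u)-\frac\theta2\|u-f\|^2=\tau A(f)+\{\theta^{-1/2}C(f)+o_\rho(1)+o(1)\}t^3.
\end{equation}
In both cases $\nabla u$ stays in a compact subset of $(0,\infty)^d$, and
\[
\beta\leq1,\qquad\int\beta\leq Ch^2,\qquad|\nabla\beta|\leq\beta/t,\qquad h^2|\nabla^2u|\leq C\beta/C_1,
\]
where the last $C$ does not depend on $C_1$.

With the fields of Proposition~\ref{P3}, put
\[
\psi_\alpha:=(1-\beta)c_\alpha(\nabla u),\qquad v:=u+\sum_\alpha\psi_\alpha W_{\alpha,1-\eta}.
\]
The amplitudes are at most $Cw/m=Ch^3$. For $C_1$ large,
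\[
\sum_\alpha\bigl(\alpha_j\psi_\alpha+Ch^3|\partial_j\psi_\alpha|\bigr)\leq(1-\beta)\partial_ju+C\beta\Bigl(\frac w{mt}+\frac1{C_1}\Bigr)\leq\partial_ju.
\]
So $v$ is increasing, by \eqref{eq:product}. Moreover $|v-u|\leq Cw/m$, and by Propositions~\ref{P2} and~\ref{P3},
\[
\E\langle\epsilon,v-f\rangle_n\geq\tau\{A(u)-Ch^2-Cw^{1-d/2}\}.
\]
This proves the lower bound in \eqref{eq:expansion} for $d\leq6$. For $d\geq7$ we have $\|u-f\|=O(t^{3/2})$ and $w/m=o(t^{3/2})$, so the lower bound follows from \eqref{eq:ansatz} on letting $\rho\to0$.

\medskip
\emph{Upper bound.} Let $u$ now be the maximiser for $\V(\theta)$. It is the isotonic regression of $f(X_i)+\epsilon_i/\theta$, so $\sup|u|\leq C+\max_i|\epsilon_i|/\theta$. Let
\[
\varphi:=\prod_F\varphi_0\bigl(\dist(\cdot,F)/(\rho t)\bigr),
\]
where $\varphi_0$ is $0$ on $[0,1]$, linear on $[1,2]$ and $1$ thereafter. Let $\mathcal S$ be the set within distance $2\rho t$ of the boundary. Since $1-\varphi\leq1_{\mathcal S}$, we have $\V(\theta)\leq\V_1+\V_2$, where
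\begin{align*}
\V_1&:=\langle\epsilon,\varphi(u-f)\rangle_n-\frac\theta2\bigl\langle1-\tfrac121_{\mathcal S},(u-f)^2\bigr\rangle_n,\\
\V_2&:=\langle\epsilon,(1-\varphi)(u-f)\rangle_n-\frac\theta4\bigl\langle1-\varphi,(u-f)^2\bigr\rangle_n.
\end{align*}
The function $1-\varphi$ is a mixture of indicators of complements of boxes. Each such complement is a disjoint union of $O(t^{1-d})$ boxes of diameter $O(t)$ and volume $O(\rho t^d)$, with constants independent of $\rho$. Lemma~\ref{L3}, in its form without logarithms, gives $\E\V_2\leq o_\rho(1)t^3$.

For $\V_1$, take $\nu_\rho$ from Lemma~\ref{L5}, with $C_2:=2\max_j\sup(1/S_j)$. Define
\[
y_j:=\prod_{F\perp e_j}\nu_\rho(\xi_F)\prod_{F\not\perp e_j}\nu_\rho(\xi_F)^{-1/(d-1)},\qquad a:=(\partial_jf/y_j)_{j=1}^d,\qquad\lambda:=\nabla G(a).
\]
Since $\prod_jy_j=1$, we have $\lambda_j=y_jG(\nabla f)/(d\,\partial_jf)$. The field $a$ stays in a compact subset of $(0,\infty)^d$, and $|\nabla a|$ is $O(1/t)$ in the layer and $O(1)$ elsewhere.

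Apply Proposition~\ref{P1}(b) with $k\asymp m/w$ and $\chi_\alpha:=\varphi c_\alpha(a)$, and use $G(a_\alpha(u))\leq\nabla G(\alpha)\cdot a_\alpha(u)$. With $\lambda_h:=\sum_\alpha\chi_\alpha\nabla G(\alpha)$, we get
\begin{equation}\label{eq:calib}
\langle\epsilon,\varphi u\rangle_n\leq(1+C\eta)\tau\Bigl(-\int u\dv\lambda_h+\int\omega_k\varpi\Bigr)+\frac{\Delta\sup|u|}m
\end{equation}
for any $\varpi\geq C\sum_\alpha|\nabla\chi_\alpha|$. We can choose $\varpi$ to vanish within distance $\rho t/2$ of the boundary and to be constant outside the layer, with $\int\varpi\leq C/h$ and $|\nabla\varpi|\leq C/(ht^2)$. As $\omega_k(x)\leq u(x+\one/k)-u(x-\one/k)$ and $1/(hk)\asymp h^2$,
\[
\int\omega_k\varpi\leq Ch^2+\int(u-f)b_1,\qquad b_1:=\varpi(\cdot-\one/k)-\varpi(\cdot+\one/k).
\]
Here $b_1$ is supported in the layer and $\tau|b_1|\leq Ch^2$. Also, $\lambda_h=\varphi\lambda+O(h^2)$, so integration by parts turns \eqref{eq:calib} into
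\begin{equation}\label{eq:calib2}
\langle\epsilon,\varphi u\rangle_n\leq\tau\int\lambda\cdot\nabla f+C\tau h^2+\int b(u-f)+\frac{\Delta\sup|u|}m,
\end{equation}
where $b:=(1+C\eta)\tau(b_1-\dv\lambda_h)$. The last term has expectation $O(r_n)$.

The function $b$ is deterministic. It is $O(t+h^2)$ in the layer and $O(\tau)$ elsewhere. Decompose $u$ and $f$ into level sets and apply the second part of Lemma~\ref{L3} to the cube and to $2d$ boxes covering the layer. Since the bound on $\sup|u|$ is independent of the design, replacing $\int b(u-f)$ by $\langle b,u-f\rangle_n$ costs, in expectation, at most
\[
C\tau\{\tau+(t+h^2)t^{1-1/d}\}\log^{1/2}n=o(t^3)+O(r_n).
\]
Maximising the resulting quadratic separately at each design point, and using $\E\langle\epsilon,\varphi f\rangle_n=0$, we obtain
\begin{equation}\label{eq:V1}
\E\V_1\leq\tau\int\lambda\cdot\nabla f+\frac1{2\theta}\int b^2(1+1_{\mathcal S})+o(t^3)+O(r_n).
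\end{equation}

It remains to evaluate the integrals. The difference $b+\tau\dv(\varphi\lambda)$ is $O(th+h^2)$ in the layer and $O(\tau h)$ elsewhere. So we may replace $b$ by $\tau\dv(\varphi\lambda)$ in \eqref{eq:V1}, within the stated error. Outside the layer, $\lambda\cdot\nabla f=G(\nabla f)$ and $\dv\lambda=O(1)$. Near a single face $F$,
\[
\lambda\cdot\nabla f=G(\nabla f)\{1+\Psi(\nu_\rho(\xi_F))\}.
\]
In the part of this region outside $\mathcal S$,
\[
\frac{\{\tau\dv(\varphi\lambda)\}^2}{2\theta}=\tau G(\nabla f)\frac{\nu_\rho'(\xi_F)^2}{2d^2}+O(t^3).
\]
In the part inside $\mathcal S$, we have $\nu_\rho(\xi_F)=\rho$ and $|\nabla\varphi|\leq1/(\rho t)$. There $\tau|\dv(\varphi\lambda)|\leq C't+O(\tau)$, with $C'$ independent of $\rho$, so this part contributes $o_\rho(1)t^3+o(t^3)$. By \eqref{eq:layer} and Lemma~\ref{L5},
\[
\E\V(\theta)\leq\tau A(f)+\{\theta^{-1/2}C(f)+o_\rho(1)+o(1)\}t^3+O(r_n).
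\]
For $d\leq6$ we keep $\rho$ fixed, and for $d\geq7$ we let $n\to\infty$ and then $\rho\to0$. This proves \eqref{eq:expansion}. \qed

\section{Appendix: proofs of ancillary results}\label{S6}

The first lemma is the source of all our deterministic a priori bounds.

\begin{lemma}\label{L1}
Let $0<\beta\leq1/s$ and $\beta(s+2)<2$. Every increasing $w\in C^1([0,1]^s)$ satisfies
\[
\int(\partial_1w\cdots\partial_sw)^\beta\leq C\|w\|_{L_2}^{\beta s}.
\]
Consequently, for every box $R\subseteq\R^d$, increasing $u\in C^1(R)$ and bounded $g$,
\[
\int_RG(\nabla u)\leq C|R|^{1/2-1/d}\|u-g\|_{L_2(R)}+C|R|^{1-1/d}\osc_Rg.
\]
\end{lemma}

\begin{proof}
Cover $(0,1)$ by the intervals $[2^{-i-1},2^{-i}]$, $i\geq1$, and their reflections about $1/2$. Let $Q$ be a product of $s$ such intervals, with sides $\ell_1,\ldots,\ell_s$. The upper and lower orthants of any point of $Q$ each have volume at least $|Q|$ within the cube. Hence $\sup_Q|w|\leq\|w\|_{L_2}|Q|^{-1/2}$. Since $\int_Q\partial_jw\leq|Q|\osc_Qw/\ell_j$, H\"older's inequality gives
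\[
\int_Q\prod_j(\partial_jw)^\beta\leq|Q|^{1-\beta}(\osc_Qw)^{\beta s}\leq C\|w\|_{L_2}^{\beta s}|Q|^{1-\beta-\beta s/2}.
\]
The exponent of $|Q|$ is positive, so the sum over $Q$ converges. For the second claim, take $s=d$ and $\beta=1/d$, rescale $R$ to the unit cube, and subtract a value of $g$ from $u$.
\end{proof}

\begin{lemma}\label{L2}
The supremum $V_n(f_0)$ is finite, all maximising sequences converge in $L_2(P)$ to the same limit $T_nf_0$, and
\[
\tfrac12\|u-T_nf_0\|^2\leq V_n(f_0)-M_n(u)
\]
for every increasing $u\in C^1([0,1]^d)$.
\end{lemma}

\begin{proof}
Finiteness follows from Lemma~\ref{L1}. As $A$ is concave, for $0<s<1$ we have
\[
V_n(f_0)\geq(1-s)M_n(u)+sM_n(u')+\tfrac12s(1-s)\|u-u'\|^2.
\]
Taking $s=1/2$ shows that every maximising sequence is Cauchy, and that the limit is unique. Let $u'$ run through such a sequence, divide by $1-s$ and let $s\to1$.
\end{proof}

The next lemma uses the one statistical result that we import. By \cite[Theorem~5]{HWCS}, with a zero signal, if $l\geq2$ design points are sampled from a density on $[0,1]^d$ bounded away from zero and infinity, then
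\begin{equation}\label{eq:import}
\E|\Pi\epsilon|^2\leq Cl^{1-2/d}\log^Cl.
\end{equation}
Here $\Pi$ is the Euclidean projection onto the increasing vectors, and $C$ depends only on $d$ and the bounds on the density.

\begin{lemma}\label{L3}
Let $R\subseteq[0,1]^d$ be a box, $f\in\mathcal F_d$ and $\theta>0$. Then
\begin{multline*}
\E\sup_{u\in\mathcal F_d}\Bigl\{\langle\epsilon,(u-f)1_R\rangle_n-\frac\theta2\|(u-f)1_R\|_n^2\Bigr\}\\
\leq C_\theta\bigl(n^{-2/d}|R|^{1-2/d}+n^{-1/d}|R|^{1-1/d}\osc_Rf\bigr)\log^Cn.
\end{multline*}
For bounded $b$ supported in $R$, and with the supremum taken over upper sets,
\[
\E\sup_U\Bigl|\langle b,1_U\rangle_n-\int_Ub\,dP\Bigr|\leq C\|b\|_\infty n^{-1/d}|R|^{1-1/d}\log^Cn.
\]
If $P$ is uniform, both bounds hold without the logarithms.
\end{lemma}

\begin{proof}
Condition on the set of the $l$ indices with $X_i\in R$, and restrict all vectors to these indices. After rescaling $R$, \eqref{eq:import} applies. Let $c$ be a value of $f$ on $R$. Since the increasing vectors form a cone,
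\[
\epsilon\cdot(u-c)\leq|\Pi\epsilon|\,|u-c|\leq|\Pi\epsilon|\bigl(|u-f|+l^{1/2}\osc_Rf\bigr).
\]
So $n$ times the supremum is at most $|\Pi\epsilon|^2/(2\theta)+|\Pi\epsilon|l^{1/2}\osc_Rf-\epsilon\cdot(f-c)$. Now take expectations, using Jensen's inequality and $\E l\leq Cn|R|$.

For the second bound, symmetrisation, the contraction principle and the comparison of Rademacher with Gaussian averages \cite[Chapters~4 and~6]{LT} bound the left-hand side by $Cn^{-1}\|b\|_\infty\E\sup_U|\epsilon\cdot1_{U\cap R}|$. This supremum is at most $l^{1/2}(|\Pi\epsilon|+|\Pi(-\epsilon)|)$.

For uniform $P$, Corollary~\ref{C2} removes the logarithm from \eqref{eq:import}. This refinement is used only in the proof of Theorem~\ref{T4}.
\end{proof}

\begin{lemma}\label{L4}
In either case of Proposition~\ref{P1}, there is a variable $\Delta$ with $\E\Delta^2\leq C(k/m)^{d-2}$ such that $|Z(\varphi)|\leq\Delta$ and
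\[
Z(\varphi1_U)\leq\mu_B(\varphi)+\Delta
\]
for every upper set $U$, where $B$ is the bracket of $U$.
\end{lemma}

\begin{proof}
Let $F$ be the supremum of $Z(h)$ over a family of functions with $|h|\leq C1_E$, where $|E|\leq C/l$. Reveal the marked points one at a time. In the Poisson case, reveal instead independent Poisson components, each with total intensity at most one on $I$. Deleting the $i$th component changes $F$ by at most $\zeta_i:=Cm^{1-d}\sum|\epsilon|$, the sum being over its points in $E$. The $i$th martingale difference is thus bounded by $\zeta_i+\E\zeta_i$, and $\zeta_i$ is independent of the past. The expected number of points in $E$ is at most $Cm^d/l$. It follows that
\[
\E e^{s(F-\E F)}\leq\exp(Cs^2m^{2-d}/l),\qquad0\leq s\leq cm^{d-1}.
\]
For $l\leq m$, the maximum of $e^{Cl^{d-1}}$ such variables $(F-\E F)_+$ therefore has $L_2$ norm at most
\begin{equation}\label{eq:max}
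C\{(l/m)^{(d-2)/2}+(l/m)^{d-1}\}\leq C(l/m)^{(d-2)/2}.
\end{equation}

Write $U_l^-$ for the inner approximation of $U$ on the grid with $l^d$ cells. An upper union of cells is determined by $l^{d-2}$ monotone lattice paths, one in each two-dimensional slice. So there are at most $4^{l^{d-1}}$ such sets, and at most $16^{l^{d-1}}$ brackets. We have
\[
Z(\varphi1_U)=Z(\varphi1_{U_1^-})+\sum_{l=2,4,\ldots,k}Z\bigl(\varphi1_{U_l^-\setminus U_{l/2}^-}\bigr)+Z\bigl(\varphi1_{U\setminus U_k^-}\bigr).
\]
The first term is $0$ or $Z(\varphi)$, and $\E Z(\varphi)^2\leq Cm^{2-d}$. The $l$th term of the sum is centred for fixed $U$, is determined by $U_l^-$, and involves a set of volume at most $2d/l$. The last term is at most the maximum whose mean is $\mu_B(\varphi)$. Apply \eqref{eq:max} at each level. Since $d\geq3$, the sum of the bounds is of the order of its last term.
\end{proof}

The last lemma solves the one-dimensional problem that governs the boundary layer. Its second part is an optimal profile problem of Modica--Mortola type \cite{MM}.

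\begin{lemma}\label{L5}
Fix $C_2>0$. For small $\rho>0$ there is a smooth, non-decreasing $z_\rho$ on $[0,\infty)$ that vanishes for large arguments. There is also a Lipschitz $\nu_\rho:[0,\infty)\to[\rho,1]$ that equals $\rho$ on $[0,C_2\rho]$ and $1$ for large arguments. They can be chosen so that, as $\rho\to0$,
\[
\int_0^\infty\Bigl\{(1+z_\rho')^{1/d}-1-\frac{z_\rho^2}2\Bigr\}\to J,\qquad\int_0^\infty\Bigl\{\Psi(\nu_\rho)+\frac{\nu_\rho'^2}{2d^2}\Bigr\}\to J.
\]
\end{lemma}

\begin{proof}
The function $\Psi$ is positive on $(0,1)$ and has a non-degenerate double zero at $1$. So the solution of $\nu'=d\{2\Psi(\nu)\}^{1/2}$ with $\nu(0+)=0$ increases to $1$ exponentially fast. Put $z:=-\nu'/d$. Then $z^2=2\Psi(\nu)$, $\int z^2=J$ and
\[
z'=-d\Psi'(\nu)=\nu^{-d/(d-1)}-1\geq0.
\]
The second integral in the statement, evaluated at $\nu$, is $\int z^2=J$. The first, evaluated at $z$, is
\[
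\int\{\nu^{-1/(d-1)}-1-\Psi(\nu)\}=\frac1d\int\nu z'=\int z^2=J,
\]
because $\nu z$ vanishes at both ends.

Let $z_\rho$ be $z(\cdot+\rho)$ multiplied by a smooth cut-off that decreases from $1$ to $0$ on $[1/\rho,1/\rho+1]$. Since $z<0$, the product is non-decreasing. Let $\nu_\rho$ equal $\rho$ on $[0,C_2\rho]$, then follow a translate of $\nu$ from $\rho$ to $1-\rho$, and then rise linearly to $1$ over a unit interval. As $\rho\Psi(\rho)\to0$, both integrals converge to $J$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BM} Birg\'e, L. and Massart, P. (1993). Rates of convergence for minimum contrast estimators. \emph{Probab. Theory Related Fields} \textbf{97}.
\bibitem{BW} Bollob\'as, B. and Winkler, P. (1988). The longest chain among random points in Euclidean space. \emph{Proc. Amer. Math. Soc.} \textbf{103}.
\bibitem{CEH} Calder, J., Esedo\u{g}lu, S. and Hero, A. O. (2014). A Hamilton--Jacobi equation for the continuum limit of nondominated sorting. \emph{SIAM J. Math. Anal.} \textbf{46}.
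\bibitem{CGS} Chatterjee, S., Guntuboyina, A. and Sen, B. (2018). On matrix estimation under monotonicity constraints. \emph{Bernoulli} \textbf{24}.
\bibitem{Dai} Dai, R., Song, H., Barber, R. F. and Raskutti, G. (2020). The bias of isotonic regression. \emph{Electron. J. Stat.} \textbf{14}.
\bibitem{DM} Dal Maso, G. and Modica, L. (1986). Nonlinear stochastic homogenization and ergodic theory. \emph{J. Reine Angew. Math.} \textbf{368}.
\bibitem{DZ} Deng, H. and Zhang, C.-H. (2020). Isotonic regression in multi-dimensional spaces and graphs. \emph{Ann. Statist.} \textbf{48}.
\bibitem{DeZ} Deuschel, J.-D. and Zeitouni, O. (1995). Limiting curves for i.i.d.\ records. \emph{Ann. Probab.} \textbf{23}.
\bibitem{Dudley} Dudley, R. M. (1982). Empirical and Poisson processes on classes of sets or functions too large for central limit theorems. \emph{Z. Wahrsch. Verw. Gebiete} \textbf{61}.
\bibitem{Durot} Durot, C. (2007). On the $L_p$-error of monotonicity constrained estimators. \emph{Ann. Statist.} \textbf{35}.
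\bibitem{GW} Gao, F. and Wellner, J. A. (2007). Entropy estimate for high-dimensional monotonic functions. \emph{J. Multivariate Anal.} \textbf{98}.
\bibitem{GNP} Goldstein, L., Nourdin, I. and Peccati, G. (2017). Gaussian phase transitions and conic intrinsic volumes: Steining the Steiner formula. \emph{Ann. Appl. Probab.} \textbf{27}.
\bibitem{Han} Han, Q. (2021). Set structured global empirical risk minimizers are rate optimal in general dimensions. \emph{Ann. Statist.} \textbf{49}.
\bibitem{HSS} Han, Q., Sen, B. and Shen, Y. (2022). High dimensional asymptotics of likelihood ratio tests in the Gaussian sequence model under convex constraints. \emph{Ann. Statist.} \textbf{50}.
\bibitem{HWCS} Han, Q., Wang, T., Chatterjee, S. and Samworth, R. J. (2019). Isotonic regression in general dimensions. \emph{Ann. Statist.} \textbf{47}. Results are numbered as in arXiv:1708.09468.
\bibitem{HZ} Han, Q. and Zhang, C.-H. (2020). Limit distribution theory for block estimators in multiple isotonic regression. \emph{Ann. Statist.} \textbf{48}.
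\bibitem{KGGS} Kur, G., Gao, F., Guntuboyina, A. and Sen, B. (2024). Convex regression in multidimensions: suboptimality of least squares estimators. \emph{Ann. Statist.} \textbf{52}.
\bibitem{KPR} Kur, G., Putterman, E. and Rakhlin, A. (2023). On the variance, admissibility, and stability of empirical risk minimization. \emph{Adv. Neural Inf. Process. Syst.} \textbf{36}.
\bibitem{LT} Ledoux, M. and Talagrand, M. (1991). \emph{Probability in Banach Spaces}. Springer.
\bibitem{MM} Modica, L. and Mortola, S. (1977). Un esempio di $\Gamma$-convergenza. \emph{Boll. Un. Mat. Ital. B} \textbf{14}.
\bibitem{RWD} Robertson, T., Wright, F. T. and Dykstra, R. L. (1988). \emph{Order Restricted Statistical Inference}. Wiley.
\bibitem{Zhang} Zhang, C.-H. (2002). Risk bounds in isotonic regression. \emph{Ann. Statist.} \textbf{30}.
\end{thebibliography}

\end{document}
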